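# The free field limit and the 8π bound for the two-dimensional discrete Gaussian and sine-Gordon models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete Gaussian model and the lattice sine-Gordon model on $\mathbb Z^2$, at every temperature and every positive activity. We prove that either the heights have bounded variance and finite susceptibility, or the scaling limit is a Gaussian free field with effective temperature at least $8\pi$. The second alternative includes the critical point. The constant is the one predicted by Nelson and Kosterlitz for the universal jump. In particular, the lattice Coulomb gas screens external charges for all $\beta\le 8\pi$, however small its activity.

## 1. Introduction

### The models

Let $\beta>0$ and $z\in(0,\infty]$. For $z<\infty$ put $\lambda(dt)=e^{z\cos t}dt$; this gives the sine-Gordon model. For $z=\infty$ let $\lambda$ be counting measure on $2\pi\mathbb Z$; this gives the discrete Gaussian model. For finite connected $\Lambda\subset\mathbb Z^2$, define a probability measure on $\mathbb R^\Lambda/2\pi\mathbb Z\mathbf 1$ by
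$$\nu_\Lambda(dh)\propto\exp\Big(-\frac1{2\beta}\sum_{e\subset\Lambda}(\nabla_eh)^2\Big)\prod_{x\in\Lambda}\lambda(dh_x).$$
As $\Lambda\uparrow\mathbb Z^2$, the law of the gradients converges to a measure $\nu$ (Section 2).

Write $h(f)=\sum_xf_xh_x$ and $X(v)=\sum_ev_e\nabla_eh$, and let $|\cdot|$ be the $\ell^2$ norm. We regard a function $v$ on edges as a map $\mathbb Z^2\to\mathbb R^2$. We write $v^L\to F$ if $x\mapsto Lv^L(\lfloor Lx\rfloor)$ converges to $F$ in $L^2(\mathbb R^2;\mathbb R^2)$ as $L\to\infty$. An example is $v^L(x)=L^{-1}F(x/L)$ with $F\in C_c^\infty$. Let $\Pi$ be the orthogonal projection of $L^2(\mathbb R^2;\mathbb R^2)$ onto gradients.

**Theorem.** For every $\beta>0$ and $z\in(0,\infty]$ there is an effective temperature $\sigma=\sigma(\beta,z)\in[0,\beta)$ such that the following hold under $\nu$.

**(A) Free field limit.** If $v^L\to F$, then $X(v^L)$ converges in law, with all moments, to $N(0,\sigma\|\Pi F\|^2)$. Moreover,
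$$\operatorname{Var}(h_x-h_0)=\Big(\frac\sigma\pi+o(1)\Big)\log|x|.$$

**(B) The $8\pi$ bound.** Either $\sigma=0$ or $\sigma\ge8\pi$.

**(C) Screening.** If $\sigma=0$, there is $C<\infty$ such that for all finitely supported $f$ with $\sum_x f_x=0$,
$$\operatorname{Var}h(f)\le C|f|^2,\qquad \mathbb E e^{ih(f)}\ge e^{-C|f|^2/2}.$$

**(D) The critical point.** The function $\beta\mapsto\sigma$ is nondecreasing and right-continuous.

By linearity, (A) gives joint convergence for several test functions. Thus $h$ scales to $\sqrt\sigma$ times the Gaussian free field modulo constants.

Put $\beta_c(z)=\inf\{\beta:\sigma>0\}$, which is finite by [FS]. The theorem gives
$$\beta_c(z)>\sigma(\beta_c(z),z)\ge8\pi .$$
So the model is localized for $\beta<\beta_c$, and has a nondegenerate free field limit for every $\beta\ge\beta_c$.

In the dual Coulomb gas, $\beta$ is the inverse temperature and $\beta/\sigma$ is the dielectric constant. The quantity $-\log\mathbb Ee^{ih(f)}$ is the free energy of external charges $f$. By (C), opposite fractional charges can be separated at bounded cost whenever $\beta\le8\pi$.

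For all but countably many $\beta$, zero and periodic boundary conditions give the same state $\nu$ (Section 8).

### Previous results

The transition was predicted by Berezinskii and by Kosterlitz and Thouless [KT], and its universal jump by Nelson and Kosterlitz [NK]. The best rigorous results known to me are these.

* **The rough phase.** Fröhlich and Spencer [FS] proved logarithmic fluctuations for large $\beta$. Marchetti and Klein [MK] proved absence of screening for $\beta>8\pi$ at small activity. Renormalization group analyses at small activity are in [DH, F].
* **Scaling limits.** Bauerschmidt, Park and Rodriguez [BPR] proved the free field limit of the nearest-neighbour discrete Gaussian model for sufficiently large $\beta$. For the six-vertex model, see [DKLM], which uses its integrable structure.
* **The jump.** Lammers [L] treated a class of integer height models that includes the discrete Gaussian model. He proved that either correlations decay exponentially, or the effective temperature exceeds an unspecified universal constant.
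* **Screening.** This was known in perturbative regimes [BF, Y], and for the continuum model at the solvable point $\beta=4\pi$ [BW]. A mass gap was recently proved for the convex analogue, the sinh-Gordon model [ShG].

What is new is the free field limit on the whole rough phase including $\beta_c$, the predicted constant in (B), and screening for all $\beta\le8\pi$ and $z>0$.

I do not prove the reverse inequality $\sigma(\beta_c)\le8\pi$. Nor do I prove exponential decay of correlations in (C).

### The idea

The organizing idea has an analogue in the triviality theorem of Oh, Okamoto and Robert [OOR], which follows [HRW]. Small-scale fluctuations acting on a nonlinearity generate a quadratic term. One moves this term into the reference Gaussian and fixes its coefficient self-consistently. The limit is then either zero or governed by the new coefficient.

In [OOR] the coefficient is a mass and the remainder is small. Here the coefficient is a stiffness, and the reference Gaussian in a box is the one with the model's own covariance. The remainder is not small, but it has a sign (Lemma 1(b)). This lets us run the Kosterlitz–Thouless energy–entropy argument with $\sigma$ in place of $\beta$. Defining $\sigma$ by subadditivity is borrowed from homogenization [AKM].

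## 2. Correlation inequalities

Let $V$ be a finite set. Let $A$ be a nonnegative quadratic form on $\mathbb R^V$ whose kernel is spanned by the indicators of disjoint sets, called components. Let
$$\nu_A\propto e^{-A(h)/2}\prod_x\lambda(dh_x),$$
taken modulo shifts of each component by $2\pi\mathbb Z$.

Call $\rho\in\mathbb R^V$ *admissible* if its sum on each component is an integer, and *neutral* if these sums vanish. For admissible $\rho$ and neutral $f$, put
$$\Phi_A(\rho)=\mathbb E_A\cos h(\rho),\qquad V_A(f)=\mathbb E_Ah(f)^2.$$
We sometimes write the random variable $h(\rho)$ in place of $\rho$.

**Lemma 1.** Let $A\le A'$. Let $\rho,\rho'$ be admissible and $f$ neutral for $A$.

(a) We have $0\le\Phi_A(\rho)\le\Phi_{A'}(\rho)$ and $V_{A'}(f)\le V_A(f)$.

(b) With $\Phi=\Phi_A$,
$$\Phi(\rho+\rho')\,\Phi(\rho-\rho')\ge\Phi(\rho)^2\,\Phi(\rho')^2.\tag{1}$$
If $\Phi(\rho)>0$, then $f\mapsto\log\Phi(\rho+f)+\frac12V_A(f)$ is finite and convex on neutral $f$. Furthermore,
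$$\Phi(f)\ge e^{-V_A(f)/2},\qquad\Phi(\rho+f)\le\Phi(\rho)^{1/2}e^{V_A(f)/2}.\tag{2}$$

(c) We have $|\Phi_{A'}(f)-\Phi_A(f)|\le e^{V_A(f)}\big(V_A(f)-V_{A'}(f)\big)^{1/2}$.

(d) Under $\nu_\Lambda$, we have $\mathbb Ee^{X(v)}\le e^{\beta|v|^2/2}$.

Parts (a) and (d) are classical [G, FP]. For lattice Gaussians, (1) is due to Regev and Stephens-Davidowitz [RS]. Part (c) is in the spirit of [MMP].

*Proof.* It suffices to prove (a), (1), (c) and (d) for $A>0$ and $z<\infty$. The case $z=\infty$ follows by letting $z\to\infty$. For degenerate forms, add $\epsilon|h|^2$ and let $\epsilon\downarrow0$. After normalization, the periodization of $e^{-\epsilon|h|^2/2}$ converges boundedly to a constant, so all expectations converge.

Take independent $h\sim\nu_{A'}$ and $\tilde h\sim\nu_A$. Put $U=\tilde h+h$, $W=\tilde h-h$ and $B=A'-A$. The density of $(U,W)$ is proportional to
$$e^{-(A/4+B/8)(U)}\,e^{-(A/4+B/8)(W)}\exp\Big(\tfrac14B(U,W)+2z\sum_x\cos\tfrac{U_x}2\cos\tfrac{W_x}2\Big).$$
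Write $B$ as a sum of squares and expand the last exponential. This shows that
$$[F,G]:=\mathbb E\,F(U)G(W)$$
is a positive semidefinite symmetric form.

Taking $F(U)=\sin U(\rho/2)$ gives $[F,F]=\frac12(\Phi_{A'}(\rho)-\Phi_A(\rho))$. Taking $F(U)=U(f)$ gives $[F,F]=V_A(f)-V_{A'}(f)$. When $A'=A$,
$$[\cos U(a),\cos U(b)]=\Phi(a+b)\Phi(a-b).$$
The case $a=b$ gives $\Phi\ge0$, which completes (a). Cauchy–Schwarz with $a,b=(\rho\pm\rho')/2$ gives (1).

Use (1) with $\rho'=tf$ and $t$ small. Iterating shows that positivity of $\Phi$ propagates along neutral directions. Expanding to second order in $t$ gives the convexity. Convexity and evenness give the first bound in (2). The second follows from (1) applied to the pair $(\rho+f,f)$.

For (c), put $\varphi(t)=\Phi_{A'}(tf)$ and $\tilde\varphi(t)=\Phi_A(tf)$. Then
$$[\sin U(tf),U(f)]=\varphi'\tilde\varphi-\varphi\tilde\varphi'.$$
By Cauchy–Schwarz this is at most $(V_A(f)-V_{A'}(f))^{1/2}$ in absolute value. Divide by $\tilde\varphi^2\ge e^{-V_A(f)}$ and integrate over $t\in[0,1]$.

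For (d), let $\mathbb E_0$ be the Gaussian expectation with form $A$, and let $w(h)=e^{z\sum\cos h_x}$. Completing the square gives
$$\mathbb E_Ae^{h(f)}=e^{\langle f,A^{-1}f\rangle/2}\,\frac{\mathbb E_0w(h+A^{-1}f)}{\mathbb E_0w(h)}.$$
The ratio is at most one because $w$ has nonnegative Fourier coefficients. If $h(f)=X(v)$ and $A\ge\beta^{-1}|\nabla h|^2$, then $\langle f,A^{-1}f\rangle\le\beta|v|^2$. ∎

By (a) and (d), gradient laws converge, with all moments, along finite connected sets increasing to any infinite connected set. The limit does not depend on the sequence. In particular $\nu$ exists and has all the symmetries of $\mathbb Z^2$.

Write $Q_\Lambda(v)=\operatorname{Var}_\Lambda X(v)$ and $Q=Q_{\mathbb Z^2}$. Suppose $v=\sum_iv^i+v'$, where the $v^i$ live on the edges of disjoint connected sets $\Lambda^i\subset\Lambda$. Deleting all other edges and using (a) and (d) gives
$$Q_\Lambda(v)^{1/2}\le\Big(\sum_iQ_{\Lambda^i}(v^i)\Big)^{1/2}+\sqrt\beta\,|v'|.\tag{3}$$

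## 3. The effective temperature

Let $\Lambda_\ell=\{1,\dots,\ell\}^2$ with $\ell\ge2$, and let $\mathbf e$ be the indicator of its horizontal edges. Define
$$\sigma_\ell=Q_{\Lambda_\ell}(\mathbf e)/|\mathbf e|^2\le\beta.$$

Tile $\mathbb Z^2$ by translates of $\Lambda_\ell$. Consider the fields that are constant on the horizontal edges, and constant on the vertical edges, of each tile contained in $\Lambda$, and that vanish on all other edges. Let $P_\ell$ be the orthogonal projection onto these fields. In a single tile, the horizontal and vertical sums are uncorrelated by reflection symmetry. So (3) gives
$$Q_\Lambda(v)^{1/2}\le\sqrt{\sigma_\ell}\,|v|+\sqrt\beta\,|v-P_\ell v|.\tag{4}$$

Taking $\Lambda=\Lambda_L$ and $v=\mathbf e$ gives $\limsup_L\sqrt{\sigma_L}\le\sqrt{\sigma_\ell}+\sqrt{\beta/\ell}$. Hence
$$\sigma:=\lim_{\ell\to\infty}\sigma_\ell\ \text{ exists, and }\ \sqrt\sigma=\inf_\ell\big(\sqrt{\sigma_\ell}+\sqrt{\beta/\ell}\big).$$
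Each $\sigma_\ell$ is continuous and nondecreasing in $\beta$. So $\sigma$ is nondecreasing and upper semicontinuous, which proves **(D)**.

The form $Q$ is bounded and translation invariant, and it vanishes on the circulation around a face. It is therefore a Fourier multiplier of the form
$$Q(v)=\int_{[-\pi,\pi]^2}s(k)\,|\widehat{\Pi_0v}(k)|^2\frac{dk}{(2\pi)^2},\qquad0\le s\le\beta,\tag{5}$$
where $\Pi_0$ projects onto discrete gradients.

If $\hat v$ is supported in $\{|k|\le t\}$, Poincaré's inequality on the tiles gives $|v-P_\ell v|\le(\ell^{-1/2}+C\ell t)|v|$. Insert this in (4), let $t\to0$, and then let $\ell\to\infty$. We obtain
$$\operatorname*{ess\,lim\,sup}_{k\to0}\,s(k)\le\sigma.\tag{6}$$

## 4. A matching lower bound

We now show that the value $\sigma$, defined with free boundaries, is attained in the bulk. The tool is reflection positivity in both the axis and the diagonal directions.

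Consider an infinite strip of finite width that is a union of translates of a finite connected *slab*. Consecutive slabs share one column of vertices. Assume that a reflection of the slab exchanges its two end columns, consistently with the translation.

Let $Y_0$ be a linear function of the gradients in slab $0$, and suppose the reflection multiplies it by $\epsilon\in\{\pm1\}$. Let $Y_j$ be its translates, and put $c_j=\operatorname{Cov}(Y_0,Y_j)$ in the infinite strip. Let $\operatorname{Var}_n$ refer to the model on slabs $0,\dots,n-1$ alone.

**Lemma 2.** We have
$$\lim_{n\to\infty}\frac1n\operatorname{Var}_n\Big(\sum_{j=0}^{n-1}(-\epsilon)^jY_j\Big)=\sum_{j\in\mathbb Z}(-\epsilon)^jc_j\le c_0.$$
If the strip is horizontal, the slab consists of two adjacent columns, and $\epsilon=-1$, then $c_j\le0$ for all $j\ne0$.

*Proof.* Work in $L^2$ of column configurations modulo $2\pi\mathbb Z\mathbf 1$, with measure $\prod\lambda$. Let $\mathsf T$ be the transfer operator of one slab. Its kernel is obtained by integrating over the interior and summing over the relative shift of the two end columns. The energy of any edge within an end column is shared equally between the two slabs containing it. Let $\mathsf Y$ be the same operator with $Y_0$ inserted. Then $\mathsf T^*=\mathsf T$ and $\mathsf Y^*=\epsilon\mathsf Y$.

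Since the slab is connected, these kernels have Gaussian decay in the oscillations of both columns. So does the kernel with $Y_0^2$ inserted. Hence $\mathsf T$ is compact, and its kernel is strictly positive. Normalize its top eigenvalue to $1$. By the Perron–Frobenius theorem, this eigenvalue is simple, its unit eigenvector $\psi>0$ is even in $h$, and $\|\mathsf T\|<1$ on $\psi^\perp$.

For $i<j$, the finite-strip covariance is
$$\operatorname{Cov}_n(Y_i,Y_j)=\frac{\langle \mathsf b,\mathsf T^i\,\mathsf Y\,\mathsf T^{j-i-1}\,\mathsf Y\,\mathsf T^{n-j-1}\mathsf b\rangle}{\langle \mathsf b,\mathsf T^n\mathsf b\rangle}.$$
Here $\mathsf b$ is a bounded, positive, even boundary weight, which each of the kernels maps into $L^2$. The vectors $\mathsf Y\mathsf T^k\mathsf b$ are odd, hence orthogonal to $\psi$. So the covariances decay exponentially in $j-i$, uniformly in $n$, and they converge to $c_{j-i}$ away from the ends. This proves the equality in the lemma.

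With $\varphi=\mathsf Y\psi\perp\psi$, we have $c_j=\epsilon\langle\varphi,\mathsf T^{j-1}\varphi\rangle$ for $j\ge1$. Therefore
$$\sum_{j\ge1}(-\epsilon)^jc_j=-\langle\varphi,(1+\epsilon\mathsf T)^{-1}\varphi\rangle\le0.$$
In the horizontal case, the kernel of $\mathsf T$ is a periodized Gaussian, multiplied on both sides by the same positive function. So $\mathsf T\ge0$, which gives the last assertion. ∎

Put $\xi=x_1+x_2$ and $\zeta=x_1-x_2$. Define
$$G(x)=\sin\frac{\pi\xi}2\,\sin\frac{\pi\zeta}2\;\mathbf 1_{\{0\le\xi,\zeta\le2\}},\qquad G_L(x)=G(x/L).$$

**Proposition 3.** For every $L\ge1$, we have $Q(\nabla G_L)\ge\sigma|\nabla G_L|^2$. Also $\sigma<\beta$.

*Proof.* **Step 1: functions of one coordinate.** Take a horizontal strip with $W$ rows, and let $Y_j$ be the sum of the gradients between columns $j$ and $j+1$. Cut a large square into such strips. Then (3) and Lemma 2 give $\sum_jc_j\ge\sigma W$. Since $c_j\le0$ for $j\neq0$,
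$$\sum_{i,j}a_ia_jc_{i-j}\ge\Big(\sum_jc_j\Big)\sum_ia_i^2\ge\sigma W\sum_ia_i^2.$$
Variances increase when the domain shrinks. Hence, for every axis-parallel rectangle $\Lambda$ and every $g$ depending on only one coordinate,
$$Q_\Lambda(\nabla g)\ge\sigma|\nabla g|^2.\tag{7}$$

Apply (7) to a single edge. Let $\hat\lambda_n>0$ be the Fourier coefficients of $\lambda$. The gradient has law proportional to $e^{-t^2/2\beta}\sum_n\hat\lambda_n^2e^{int}$. Hence
$$\sigma\le\beta-\beta^2\,\frac{\sum_nn^2\hat\lambda_n^2e^{-\beta n^2/2}}{\sum_n\hat\lambda_n^2e^{-\beta n^2/2}}<\beta.$$

**Step 2: a function periodic along the diagonals.** Let
$$g=\tfrac12\big(\cos(\pi x_2/L)-\cos(\pi x_1/L)\big)=\sin\frac{\pi\xi}{2L}\,\sin\frac{\pi\zeta}{2L}.$$
Take $\Lambda=[0,R]^2$ with $R$ an odd multiple of $L$. The reflection $x_1\mapsto R-x_1$ changes the sign of one cosine and fixes the other. Their contributions to $X(\nabla g)$ are therefore uncorrelated, so (7) holds for this $g$ and $\Lambda$.

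The lines $\xi\in2L\mathbb Z$ and $\zeta\in2L\mathbb Z$ divide the edges into cells. On cell $(i,j)$, the function $g$ is $(-1)^{i+j}$ times a translate of $G_L$. Let $Y_{ij}$ be the corresponding translate of $X(\nabla G_L)$, and put $\mathcal E=|\nabla G_L|^2$.

Let $D_{a,b}=\{0\le\xi\le2La,\ 0\le\zeta\le2Lb\}$. Pack $[0,R]^2$ with translates of $D_{a,b}$, separated by gaps one cell wide. As $R\to\infty$, the unused fraction of cells is at most $1/a+1/b$. So (3) gives
$$\sqrt{\sigma\mathcal E}\le\Big(\frac{Q_{D_{a,b}}(\nabla g)}{ab}\Big)^{1/2}+\sqrt{\beta\mathcal E\,(1/a+1/b)}.\tag{8}$$

**Step 3: isolating one cell.** Apply Lemma 2 with $\epsilon=1$ in the strip $\{0\le\zeta\le2Lb\}$, using slabs one cell thick. Letting $a\to\infty$ in (8) gives, in this strip,
$$\operatorname{Var}\Big(\sum_{j=0}^{b-1}(-1)^jY_{0j}\Big)\ge b\,\mathcal E\big(\sqrt\sigma-\sqrt{\beta/b}\big)_+^2.$$
By monotonicity, the same bound holds in $\{|\xi|\le R,\ 0\le\zeta\le2Lb\}$ for every $R\ge2L$.

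Now fix $R$, let $b\to\infty$, and apply Lemma 2 in the strip $\{|\xi|\le R\}$. This gives $\operatorname{Var}Y_{00}\ge\sigma\mathcal E$ in that strip. Finally let $R\to\infty$. ∎

## 5. Proof of (A)

**The covariance.** The densities $L^{-2}|\widehat{\nabla G_L}(k/L)|^2$ on $[-\pi L,\pi L]^2$ converge pointwise to $|k|^2|\hat G(k)|^2$. Their integrals also converge, so they converge in $L^1$. Combining (5), (6) and Proposition 3 gives
$$\int|s(k/L)-\sigma|\,|k|^2|\hat G(k)|^2\,dk\longrightarrow0.$$
The analytic function $\hat G$ is nonzero almost everywhere. Since $s$ is bounded, it follows that
$$s(\cdot/L)\to\sigma\quad\text{in }L^1_{\rm loc}(\mathbb R^2).\tag{9}$$

By (5) and (9),
$$Q(v^L)\to\sigma\|\Pi F\|^2\quad\text{whenever }v^L\to F.\tag{10}$$
This is immediate when $v^L$ samples some $F\in C_c^\infty$. The general case follows by approximation, using $Q(v)\le\beta|v|^2$.

Formula (5) also gives
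$$\operatorname{Var}(h_x-h_0)=\int s(k)\,\frac{|e^{ik\cdot x}-1|^2}{|e^{ik_1}-1|^2+|e^{ik_2}-1|^2}\,\frac{dk}{(2\pi)^2}.$$
With $s\equiv1$ the integral equals $\pi^{-1}\log|x|+O(1)$. The fraction is at most $C\min(|k|^{-2},|x|^2)$. Applying (9) on dyadic annuli shows that replacing $s$ by $\sigma$ changes the integral by $o(\log|x|)$.

**Gaussianity.** By (10) and approximation, we may assume that $F=\Pi F$ and that each $v^L$ has finite support. Put $\ell=\lfloor\sqrt L\rfloor$ and $w^L=P_\ell v^L$. Then $w^L\to F$, so it suffices to study $X(w^L)$.

Delete the edges between tiles. Then $X(w^L)$ becomes a sum of independent centred variables, with total variance
$$\sigma_\ell|w^L|^2\to\sigma\|F\|^2.$$
The largest norm of $w^L$ on a single tile tends to zero. By Lemma 1(d) and Lyapunov's theorem, the sum converges in law to $N(0,\sigma\|F\|^2)$.

Under $\nu$ the variance has the same limit, by (10). Lemma 1(c) passes to infinite volume, and shows that the two characteristic functions have the same limit. Moments converge by Lemma 1(d). This proves **(A)**. ∎

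## 6. Proof of (B)

### The effective activity of a box

In $\Lambda_L$, let $u_E,u_W,u_N,u_S$ be the averages of $h$ on the four sides, and let $\bar h$ be its average over the box. Put
$$m=\tfrac14(u_E+u_W+u_N+u_S),$$
$$p=u_E-u_W,\qquad q=u_N-u_S,\qquad r=u_E+u_W-u_N-u_S.$$

Summation by parts gives
$$u_E+u_W-2\bar h=\sum_{(x,x+e_1)\subset\Lambda_L}\frac{2x_1-L}{L^2}\,(h_{x+e_1}-h_x),\tag{11}$$
and similarly in the vertical direction. By Lemma 1(d), the variables $p,q,r$ and $m-\bar h$ are uniformly sub-Gaussian. By symmetry, $p,q,r$ are uncorrelated. Hence
$$V_L(\kappa):=\operatorname{Var}_{\Lambda_L}(\kappa_1p+\kappa_2q+\kappa_3r)\le\sigma_L(\kappa_1^2+\kappa_2^2)+2\beta\kappa_3^2.$$

Let $j=(j_E,j_W,j_N,j_S)$ have sum $n\in\mathbb Z$. Then $j\cdot u=nm+\kappa_1p+\kappa_2q+\kappa_3r$, where
$$\kappa_1=\frac{j_E-j_W}2,\qquad\kappa_2=\frac{j_N-j_S}2,\qquad\kappa_3=\frac{j_E+j_W-j_N-j_S}4.$$
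Define
$$\phi_L(j)=\mathbb E_{\Lambda_L}\cos(j\cdot u),\qquad y_L(n)=\mathbb E_{\Lambda_L}\cos(nm),\qquad y_L=y_L(1).$$

Comparison with an isolated site gives $\mathbb E_{\Lambda_L}\cos h_x>0$. Hence $y_L>0$ by Lemma 1(b). Moreover,
$$y_L(n)\,e^{-V_L(\kappa)/2}\le\phi_L(j)\le y_L(n)^{1/2}e^{V_L(\kappa)/2}.\tag{12}$$
The upper bound is (2). For the lower bound we may assume $y_L(n)>0$. Then $\log\phi_L+\frac12V_L$ is convex in $\kappa$ and invariant under the symmetries of the square. Every orbit of $\kappa$ has mean zero, so the minimum is at $\kappa=0$.

**Lemma 4.** If $\sigma>0$, then $y_L\to0$.

*Proof.* Let $\bar h'$ be the average of $h$ over $\Lambda_L+KLe_1$. By Lemma 1(a) and (A),
$$\big(\mathbb E_{\Lambda_L}\cos\bar h\big)^2\le\mathbb E_\nu\cos(\bar h'-\bar h)\longrightarrow e^{-\sigma I_K/2}.$$
Here $I_K$ is the squared $\dot H^{-1}$ norm of the difference of the indicators of two unit squares, translated by $Ke_1$. It tends to infinity with $K$. So $\mathbb E_{\Lambda_L}\cos\bar h\to0$. Since $m-\bar h$ has bounded variance, (2) gives $y_L\to0$. ∎

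Part **(B)** follows from Lemma 4 and the next proposition.

**Proposition 5.** If $\sigma<8\pi$, then $\limsup_Ly_L>0$.

Its proof needs a way to glue boxes and a choice of flow.

### Gluing boxes

Divide $\Lambda_{KL}$ into a $K\times K$ grid $\mathcal B$ of boxes of side $L$. For an interface $e=(b,b')$ between adjacent boxes, let $J_e$ be the side average in $b'$ minus the facing side average in $b$. It is the mean of $\nabla h$ over the $L$ edges crossing the interface.

Let $A^\delta$ be the sum of the forms of the separate boxes, plus $\delta^{-1}\sum_eJ_e^2$. By Cauchy–Schwarz,
$$A^\delta\le\beta^{-1}\sum_{e\subset\Lambda_{KL}}(\nabla_eh)^2\qquad\text{if }L\ge\beta/\delta.\tag{13}$$

A *flow* $j$ assigns to each box $b$ four outflows $j^b\in\mathbb R^4$. They must be opposite across each interface, and their sum $n_b$ must be an integer. Let $\mathcal F(\mathbf t)$ be the set of flows with prescribed outflows $\mathbf t$ on the $4K$ outer sides, where $\mathbf t$ has integer sum. It is a coset of the group $\mathcal F(0)$, and we give it the translate of a fixed Haar measure. Put
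$$w(j)=\exp\Big(-\frac\delta2\sum_{\text{interfaces}}j_e^2\Big)\prod_b\phi_L(j^b),\qquad Z(\mathbf t)=\int_{\mathcal F(\mathbf t)}w(j)\,dj.$$
Then
$$\mathbb E_{A^\delta}\cos(\mathbf t\cdot u)=Z(\mathbf t)/Z(0).\tag{14}$$

To see this, sample the boxes independently and choose a representative of each modulo $2\pi$. The measure $\nu_{A^\delta}$ is obtained by summing over the relative shifts of the boxes with weight $\prod_e e^{-J_e^2/2\delta}$. Write each factor as a constant times $\int e^{-\delta j_e^2/2-ij_eJ_e}dj_e$. Poisson summation over the shifts forces $n_b\in\mathbb Z$, and the expectation factorizes into $\prod_b\phi_L(j^b)$.

By (1), for any two flows $j^*$ and $j$,
$$\tfrac12\big(w(j^*+j)+w(j^*-j)\big)\ge\sqrt{w(j^*+j)\,w(j^*-j)}\ge w(j^*)\,w(j).\tag{15}$$

### A unit flow

From now on $\mathbf t\equiv1/(4K)$. Then $\mathbf t\cdot u$ is the variable $m$ of the large box $\Lambda_{KL}$. Identify $\mathcal B$ with the unit squares of $[0,K]^2$. Let $b_0$ be a box whose centre $x_0$ is at distance at least $K/4$ from the boundary.

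We claim there is $j^*\in\mathcal F(\mathbf t)$ with $n_b=\mathbf 1_{b=b_0}$ and
$$\frac12\sum_b|j^{*b}|^2\le\frac{\log K}{2\pi}+C,\qquad\sum_b\kappa_3(j^{*b})^2\le C,\tag{16}$$
where $C$ is absolute.

Start from the field $(x-x_0)/(2\pi|x-x_0|^2)$, which has total outward flux one. Add a divergence-free field $\nabla^\perp[\psi(x/K)]$ that makes the boundary flux uniform. The required boundary values of $\psi$ on the unit square are continuous, and smooth on each side with uniform bounds. They extend with bounded $C^2$ norm: add the linear interpolations between the two pairs of opposite sides, and subtract the bilinear interpolation of the corners.

Let $j^*$ record the fluxes of the resulting field through the sides of the boxes. On a box at distance $d\ge1$ from $b_0$, the field has size at most $1/(2\pi d)+C/K$ at the centre, and varies by $O(d^{-2})$. In particular $\kappa_3=O(d^{-2})$. Summing over boxes gives (16).

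We have $\kappa_1^2+\kappa_2^2\le\frac12|j^b|^2$ and $\sum_ej_e^2\le\frac12\sum_b|j^b|^2$. So for $\delta\le1$, (12) and (16) give
$$w(j^*)\ge c\,y_L\,K^{-(\sigma_L+\delta)/4\pi},\qquad c=c(\beta)>0.\tag{17}$$
This is the energy cost of one charge, measured with the self-consistent temperature $\sigma_L$.

### Proof of Proposition 5

Suppose that $y_L\to0$. Choose $\delta\le1$ with $\sigma+\delta<8\pi$. Then fix $K$ so large that there are at least $K^2/8$ choices of $b_0$, and
$$\frac c8\,K^{2-(\sigma+\delta)/4\pi}>2.$$

Take a subsequence that realizes $\liminf_L y_{KL}/y_L$ and along which $y_L(n)\to a_n$ for every $n$. By (1), the set $S=\{n:a_n>0\}$ is a subgroup of $\mathbb Z$. By assumption, $1\notin S$.

Let $\mathcal F_S\subset\mathcal F(0)$ be the subgroup of flows with all $n_b\in S$, and put $Z_S=\int_{\mathcal F_S}w$. By (12) and dominated convergence, $Z(0)-Z_S\to0$. By (12) with $n=0$, $Z_S$ stays bounded away from zero. Hence $Z_S/Z(0)\to1$.

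Since $1\notin S$, the cosets $j^*+\mathcal F_S$ for different $b_0$ are disjoint. By (15), each contributes at least $w(j^*)Z_S$ to $Z(\mathbf t)$. Combining Lemma 1(a), (13), (14) and (17),
$$y_{KL}\ge\frac{Z(\mathbf t)}{Z(0)}\ge(1-o(1))\,\frac c8\,K^{2-(\sigma_L+\delta)/4\pi}\,y_L$$
along the subsequence.

Therefore $\liminf y_{KL}/y_L>2$, so $y_{KL}\ge2y_L$ for all large $L$. Iterating contradicts $0<y_L\le1$. ∎

## 7. Proof of (C)

Assume that $\sigma=0$. By (11), and (4) with $\ell=\lfloor\sqrt L\rfloor$, the variables $p,q,r$ tend to zero in $L^2(\nu_{\Lambda_L})$.

**Lemma 6.** We have $\limsup_Ly_L=1$.

*Proof.* Pass to a subsequence along which $y_L(n)\to a_n$ for all $n$, with $a_1=\limsup y_L$. By Proposition 5, $a_1>0$.

Divide $\Lambda_{2L}$ into four boxes, and let $b$ be one of them. The difference between $m^b$ and the variable $m$ of $\Lambda_{2L}$ is a fixed linear combination of the jumps $J_e$ and the variables $p,q,r$ of the four boxes. Since $\operatorname{Var}J_e\le\beta/L$, this difference tends to zero in $L^2$. So
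$$y_{2L}=\mathbb E_{\Lambda_{2L}}\cos m^b+o(1).$$

Bound the right side from below by keeping only the two boxes $b,b'$ at one interface, glued with $\delta=1$. The periodized gluing weight is proportional to $\sum_ne^{-n^2/2}\cos(nJ)$, and $J=m^{b'}-m^b+o(1)$. In the limit we get
$$a_1\ge\frac{\sum_ne^{-n^2/2}\,a_n\,(a_{n+1}+a_{n-1})/2}{\sum_ne^{-n^2/2}\,a_n^2}.$$
By (1), for every $n$,
$$\tfrac12(a_{n+1}+a_{n-1})\ge\sqrt{a_{n+1}a_{n-1}}\ge a_na_1.$$
Since $a_1>0$, both inequalities must be equalities at $n=1$. Thus $(a_2+1)/2=\sqrt{a_2}=a_1^2$, which forces $a_1=1$. ∎

We finish with a Peierls argument for $\nu_{A^\delta}$, uniformly in $K\ge2$.

**Block variables.** Represent each box with $|m|\le\pi$, breaking ties by a fair coin. Let $\varepsilon^b\in\mathbb R^4$ be the side averages of this representative, and let $\mu$ be their law in an isolated box. The law $\mu$ is symmetric and has uniformly bounded exponential moments. Along the subsequence of Lemma 6 it converges to the point mass at $0$.

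Under $\nu_{A^\delta}$ we have $u^b=\varepsilon^b+2\pi N_b\mathbf 1$, with integer heights $N_b$. The joint law is proportional to
$$\prod_ee^{-J_e^2/2\delta}\prod_b\mu(d\varepsilon^b).$$
Let $d_e=\nabla_eN$. The only constraint on $d$ is that it has zero circulation around each face of the grid $\mathcal B$.

**Choice of constants.** Fix a small absolute constant $\tau>0$. Choose $\delta\le1$, and then $\eta\le1$, so that $\omega=e^{-2\eta^2/\delta}\ge\frac12$ and
$$\omega^{-1}-1+2\sum_{d\ne0}e^{|d|-(2\pi|d|-2)^2/2\delta}\le\tau.$$
Call $b$ *good* if $|\varepsilon^b|_\infty\le\eta$. Let $\chi_e$ be the indicator that $d_e=0$ and both endpoints of $e$ are good. Then
$$\omega^{-1}e^{-J_e^2/2\delta}=\chi_e+w_e\qquad\text{with }w_e\ge0.$$

Put $g_b=1$ if $b$ is good, and $g_b=C_1\tau^{-1}e^{|\varepsilon^b|_\infty}$ otherwise. For a suitable absolute $C_1\ge1$, and $e=(b,b')$,
$$\sum_{d_e\in\mathbb Z}e^{|d_e|}\,w_e\le\tau\,g_b\,g_{b'}.\tag{18}$$
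Finally, fix $L\ge\beta/\delta$ in the subsequence, so large that $\mu(g^4)\le2\mu(\text{good})$.

**Contours.** Expand $\prod_e(\chi_e+w_e)$, and let $\Gamma$ be the random set of edges at which $w_e$ is chosen. Split $\Gamma$ into components $\gamma$, where two edges are adjacent if they share an endpoint or a bounded face.

The data of $\gamma$ are the $d_e$ on its edges and the $\varepsilon^b$ at their endpoints. All weights and constraints factorize over components. So, given $\Gamma$, the data of different components and of the untouched boxes are independent. Each is symmetric under a change of sign.

Removing a component leaves an allowed $\Gamma$. A component has at most $2|\gamma|$ endpoints, each incident to at most four edges. Hence (18) gives
$$\mathbb E\big[e^{\sum_{e\in\gamma}|d_e|}\,;\ \gamma\text{ is a component of }\Gamma\big]\le\tau^{|\gamma|}\Big(\frac{\mu(g^4)}{\mu(\text{good})}\Big)^{2|\gamma|}\le(4\tau)^{|\gamma|}.\tag{19}$$

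**The variance.** The field $d\,\mathbf 1_\gamma$ is the gradient of a height function $N^\gamma$. Let $R_\gamma$ be the bounding rectangle of $\gamma$, or the whole grid if that rectangle spans the grid in some direction. Its sides are at most $C|\gamma|$, and its complement is connected or empty. We can therefore normalize $N^\gamma$ to vanish outside $R_\gamma$, with $|N^\gamma|\le\sum_{e\in\gamma}|d_e|$.

Let $\sum_bf_b=0$. Given $\Gamma$, the variable $\sum_bf_bm^b$ is a sum of independent centred contributions, one from each component and one from each untouched box. Recall that $|m^b-2\pi N_b|\le\pi$. By Cauchy–Schwarz and (19),
$$\operatorname{Var}_{A^\delta}\Big(\sum_bf_bm^b\Big)\le\pi^2\sum_bf_b^2+C\sum_\gamma(4\tau)^{|\gamma|}|\gamma|^2\sum_{b\in R_\gamma}f_b^2.$$
For each $b$, there are at most $C^n$ connected sets $\gamma$ with $|\gamma|=n$ and $b\in R_\gamma$, where $C$ is absolute. For small $\tau$, the right side is therefore at most $C\sum_bf_b^2$. By (13) and Lemma 1(a), the same bound holds under $\nu$.

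For a general finitely supported $f$ with zero sum, put $f_b=\sum_{x\in b}f_x$. Then
$$h(f)=\sum_bf_bm^b+\sum_b\sum_{x\in b}f_x(h_x-m^b).$$
We have $\sum_bf_b^2\le L^2|f|^2$. The second term equals $X(v)$ with $|v|\le C_L|f|$. Thus $\operatorname{Var}h(f)\le C|f|^2$, and (2) gives the bound on $\mathbb Ee^{ih(f)}$. This proves **(C)** and completes the proof of the theorem. ∎

## 8. Other boundary conditions

**Proposition 7.** Fix $z$. For all but countably many $\beta$, the gradient laws with zero boundary conditions and with periodic boundary conditions converge to $\nu$.

*Proof.* Pinning heights to zero is a limit of increasing quadratic forms, so Lemma 1 applies. The zero-boundary laws therefore converge to an invariant state $\nu^0$, with covariance $Q^0\le Q$. Let $e^0(\beta)\le e(\beta)$ be the variances of one gradient under $\nu^0$ and $\nu$.

Let $Z_n$ be the partition function on $\Lambda_n$, and let $Z_n^0$ be the one with its $M=4(n-1)$ boundary heights pinned. Up to a factor $e^{O(M)}$, the ratio $Z_n^0/Z_n$ is the density at $0$ of the boundary heights under $\nu_{\Lambda_n}$. When $z=\infty$, read "mass function" for "density".

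This density is at most $C^M$. For $z=\infty$ this is trivial. For $z<\infty$, condition on the interior: the conditional law is within a factor $e^{2zM}$ of a Gaussian whose precision is bounded above and below.

The density is maximal at $0$, because $\Phi\ge0$. With probability at least $\frac12$, the squared gradients along the boundary sum to at most $2\beta M$. That event has volume (or cardinality) at most $C^M$, so the density at $0$ is at least $C^{-M}$.

Thus $\log(Z_n^0/Z_n)=O(n)$, locally uniformly in $\beta$. On the other hand, monotonicity in the domain gives
$$\frac{d}{d(1/\beta)}\log\frac{Z_n^0}{Z_n}\ge n(n-1)\,\big(e(\beta)-e^0(\beta)\big).$$
Hence $e=e^0$ almost everywhere. Both functions are monotone, so they agree off a countable set.

At such $\beta$, the nonnegative form $Q-Q^0$ has zero diagonal, and so vanishes. Lemma 1(c) then gives $\nu^0=\nu$. By Lemma 1(a), the characteristic functions on a torus lie between the free and the pinned ones, so they have the same limit. ∎
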